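\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jl}{\langle\ell\rangle}
\newcommand{\tx}{\tilde x}
\newcommand{\ty}{\tilde y}
\newcommand{\Var}{\operatorname{Var}}
\allowdisplaybreaks

\begin{document}

\title{Affine isoperimetry for marginals and for projections of arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that among all Borel sets $K\subset\R^n$ of a given volume, ellipsoids maximize $\int_{G_{n,k}}|P_EK|^{-n}dE$, for every $1\le k\le n-1$. Among compact sets they are the only maximizers, up to null sets. For convex bodies this is Lutwak's conjecture on affine quermassintegrals, proved by E.~Milman and Yehudayoff. We obtain it from a sharp affinely invariant inequality for the R\'enyi entropies, of any order in $(0,1)$, of the marginals of an arbitrary density. The proof reduces to a mixed-norm inequality for the Radon transform in the plane, which we establish by a second variation argument.
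\end{abstract}

\section{Introduction}

How small can the $k$-dimensional images of a set or a measure be, if nothing is assumed about its shape? For a density $f$ on $\R^n$ and a $k$-dimensional subspace $E$, write
\[
f_E(z)=\int_{E^\perp+z}f(x)\,dx\qquad(z\in E)
\]
for the marginal density. Dann, Paouris and Pivovarov \cite{DPP} showed that if $f$ is bounded, then $f_E$ is well bounded off a small exceptional set, for all $E$ outside a subset of the Grassmannian $G_{n,k}$ of Haar measure $2e^{-kn}$. Their estimate comes from affine isoperimetric inequalities for \emph{sections}. These need no convexity: the Busemann--Straus--Grinberg inequality holds for bounded Borel sets \cite{Gar} and has functional forms \cite{DPP}. The sharp inequality for \emph{projections} has so far depended on convexity. Our main result removes this restriction. Below, $dE$ is the Haar probability measure, $P_E$ is the orthogonal projection, and $\omega_s=\pi^{s/2}/\Gamma(1+s/2)$.

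\begin{theorem}\label{thm:sets}
Let $1\le k\le n-1$ and let $K\subset\R^n$ be a Borel set with $0<|K|<\infty$. Then
\begin{equation}\label{eq:sets}
\int_{G_{n,k}}|P_EK|^{-n}\,dE\le\frac{\omega_n^k}{\omega_k^n}\,|K|^{-k}.
\end{equation}
Ellipsoids give equality. A compact set that gives equality differs from an ellipsoid by a null set.
\end{theorem}

The left-hand side defines Lutwak's affine quermassintegral, whose affine invariance is due to Grinberg \cite{Gri}. For convex bodies, the cases $k=1$ and $k=n-1$ follow from the Blaschke--Santal\'o inequality and Petty's projection inequality. Lutwak \cite{Lut} conjectured the remaining cases. Paouris and Pivovarov \cite{PP} proved them up to a factor $C^{kn}$, and Milman and Yehudayoff \cite{MY} settled the conjecture, together with its equality cases. Their proof uses convexity through shadow systems, and they raise the problem of compact sets in their final section.

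Less has been available without convexity. The case $k=1$ can be reduced to convex bodies by the Rogers--Brascamp--Lieb--Luttinger inequality. Zhang's extension \cite{Zh} of Petty's inequality counts the points of a projection with multiplicity, so it bounds a different quantity. The continuous Brascamp--Lieb inequality controls the geometric mean of $|P_EK|$, but not with the sharp constant; see \cite{Li}.

Theorem \ref{thm:sets} is the limit $a\to0$ of an inequality for marginals.

\begin{theorem}\label{thm:main}
Let $1\le k\le n-1$ and $a>0$. For every non-negative Borel function $f$ on $\R^n$,
\begin{equation}\label{eq:main}
\int_{G_{n,k}}\Big(\int_Ef_E^{\frac a{a+n}}\Big)^{-(a+n)}dE\le
\frac{\omega_a^{n-k}\,\omega_{a+n}^k}{\omega_{a+k}^n}\Big(\int_{\R^n}f^{\frac a{a+k}}\Big)^{-(a+k)}.
\end{equation}
Equality holds for $f(x)=(1-|Tx|^2)_+^{(a+k)/2}$, where $T$ is any invertible affine map.
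\end{theorem}

The inequalities of \cite{DPP} involve powers of $f_E$ larger than one, whereas (\ref{eq:main}) covers all powers in $(0,1)$. Bennett and Tao \cite{BT} proved reverse inequalities for tomographic transforms in this range, and (\ref{eq:main}) is a sharp, affinely invariant inequality of that type.

{\bf Organization: } Section \ref{sec:prelim} lists the tools. In Section \ref{sec:affine} we state a planar inequality, regularize it, and compute the second variation at a minimizer. Section \ref{sec:plane} removes the regularization. Section \ref{sec:grass} proves the two theorems, and Section \ref{sec:marg} gives their probabilistic form.

Summing a second variation over a well-normalized family of test functions is a method of Hersch \cite{He}, brought to sharp integral inequalities by Frank and Lieb \cite{FL}. E.~Milman \cite{Mil} used squares of translation modes as test functions for convex bodies. Here the test functions are built from the logarithmic derivatives of the minimizer and are summed with Lorentzian signs. The terms with the unfavorable sign are then exactly the translation modes, which cost nothing. The second induction in Section \ref{sec:grass} is modelled on the projection rolodex of \cite{MY}.

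\section{Preliminaries}\label{sec:prelim}

All functions in the inequalities below are Borel with values in $[0,\infty]$. For $u$ on $\R^2$ and $\alpha,\beta\ne0$ put
\[
\|u\|_{\alpha,\beta}=\Big(\int\Big(\int u(x_1,x_2)^\beta dx_2\Big)^{\alpha/\beta}dx_1\Big)^{1/\alpha}.
\]
If $\alpha,\beta<1$ have conjugate exponents $\alpha',\beta'$, the reverse H\"older inequality reads
\begin{equation}\label{eq:holder}
\int uw\ge\|u\|_{\alpha,\beta}\|w\|_{\alpha',\beta'}.
\end{equation}
For positive functions of finite non-zero norm, equality holds exactly when $uw$ is proportional to $u^\beta(\int u^\beta dx_2)^{\alpha/\beta-1}$. For $\beta<0$ the reverse Minkowski inequality is
\begin{equation}\label{eq:mink}
\Big\|\int u_t\,dt\Big\|_\beta\ge\int\|u_t\|_\beta\,dt,
\end{equation}
with equality if the $u_t$ are multiples of one function. If $0<q<1$ and $\gamma$ is a probability measure on $\R$, Jensen's inequality gives
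\begin{equation}\label{eq:jensen}
\int(u*\gamma)^q\ge\int u^q.
\end{equation}
This is strict if $\gamma$ is a non-degenerate Gaussian and $0<\int u^q<\infty$.

\begin{theorem}[\cite{Rog,BLL}]\label{thm:BLL}
Let $\lambda_i$ be finitely many linear functionals on $\R^d$. Let $\varphi_i\ge0$ be functions on $\R$ with symmetric decreasing rearrangements $\varphi_i^*$. Then
$\int\prod_i\varphi_i(\lambda_i(x))\,dx\le\int\prod_i\varphi_i^*(\lambda_i(x))\,dx$.
\end{theorem}

We use one result of \cite{MY}, and only for the equality case: a convex body giving equality in (\ref{eq:sets}) is an ellipsoid.

\section{Affine invariance and second variation}\label{sec:affine}

In this section and the next, $a>0$ and an integer $m\ge1$ are fixed, and
\[
A=a+m,\quad D=A+1,\quad\alpha=\frac a{a+1},\quad p=\frac aA,\quad q=\frac aD.
\]
Thus $\alpha'=-a$, $p'=-a/m$ and $q'=-a/(m+1)$. For $x=(t,h)\in\R^2$ and $\ell,b\in\R$ write
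\[
\pi_\ell x=h-\ell t,\quad\jl=\sqrt{1+\ell^2},\quad\theta=(-\ell,1)/\jl,\quad y=b/\jl.
\]
For $f\ge0$ on $\R^2$ define $\|f\|=\|f\|_{\alpha,p}$ and
\begin{gather*}
Rf(\ell,b)=\int f(t,b+\ell t)\,dt,\qquad Q_f(\ell)=\int Rf(\ell,b)^q\,db,\\
\cN(f)=\|Rf\|_{-a,q}=\Big(\int Q_f^{-D}d\ell\Big)^{-1/a}.
\end{gather*}
Since $p\le\alpha<1$, the functional $\|\cdot\|^p$ is subadditive. Let $\Lambda_0$ be the infimum of $\cN(f)/\|f\|$ over $0<\|f\|<\infty$.

\begin{theorem}\label{thm:plane}
The infimum $\Lambda_0$ is attained at $(1-|x|^2)_+^{A/2}$.
\end{theorem}

Both $\cN$ and $\|\cdot\|$ are translation invariant. A \emph{change of frame} is a map $(t,h)\mapsto(\lambda t,\lambda'h+\lambda''t)$ with $\lambda,\lambda'>0$. It acts affinely on $\ell$ and multiplies both functionals by $\lambda^{1/\alpha}\lambda'^{1/p}$. Hence the ratio is the same for all affine images of $(1-|x|^2)_+^{A/2}$.

\begin{lemma}\label{lem:two}
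For all $\ell,\ell'$ we have $|\ell-\ell'|\,\|f\|^a\le(Q_f(\ell)Q_f(\ell'))^{D/2}$. Moreover $\Lambda_0>0$.
\end{lemma}

\begin{proof}
Adding a small Gaussian, we may assume $f>0$. Let $v=Rf(\ell,\cdot)^q$, $v'=Rf(\ell',\cdot)^q$ and $w(x)=(v(\pi_\ell x)v'(\pi_{\ell'}x))^{-(m+1)/(2a)}$. By Cauchy--Schwarz, $\int fw\le(Q_f(\ell)Q_f(\ell'))^{1/2}$. Young's inequality $L^{2m/(m+1)}*L^{2m/(m+1)}\subset L^m$ gives
\[
\|w\|_{-a,p'}^{-a}\le|\ell-\ell'|^{-1}(Q_f(\ell)Q_f(\ell'))^{(m+1)/2}.
\]
The first claim now follows from (\ref{eq:holder}).

Let $N$ be a bounded truncation of $\|f\|^aQ_f^{-D}$, let $S=\sup N$, and choose $\ell_0$ with $N(\ell_0)\ge S/2$. The first claim gives $N(\ell)\le\min(S,2S^{-1}|\ell-\ell_0|^{-2})$. So $\int N\le6$, and $\Lambda_0^{-a}\le6$.
\end{proof}

\subsection{A regularized problem}

Let $V$ be a positive definite quadratic form and $\gamma$ a centered non-degenerate Gaussian measure on $\R^2$. Let $\gamma_\ell$ be the density of its image under $\pi_\ell$. We minimize
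\begin{equation}\label{eq:ratio}
\cN(F*\gamma)/\|f\|,\qquad F=fe^V.
\end{equation}
Let $\Lambda_\eps$ be the infimum when $V=\eps|x|^2$ and $\gamma$ has covariance $\eps\,\mathrm{Id}$. By (\ref{eq:jensen}), $\Lambda_\eps\ge\Lambda_0$. In defining $\Lambda_0$ it suffices, by truncation, to use bounded $f$ with compact support. For such $f$ we have $Q_{F*\gamma}\to Q_f$ pointwise as $\eps\to0$. Fatou's lemma therefore gives $\Lambda_\eps\to\Lambda_0$.

To $F$ we attach the functions
\begin{gather}
u=R(F*\gamma),\quad Q=Q_{F*\gamma},\quad\nu=Q^{-D}\Big/\int Q^{-D},\quad\kappa=u^q/Q,\notag\\
g=\nu^{1+\frac1a}\kappa^{-\frac{m+1}a}=\nu^{1+\frac1D}\big(u/\cN(F*\gamma)\big)^{-\frac{m+1}D},\label{eq:g}\\
G(x)=\iint g(\ell,b)\gamma_\ell(b-\pi_\ell x)\,db\,d\ell,\notag\\
I(t)=\int(e^VG)^{-a/m}dh,\qquad P=(e^VG)^{-a/m}I^{m-1}\Big/\int I^m.\notag
\end{gather}
Here $\nu$, $\kappa(\ell,\cdot)$ and $P$ are probability densities, $\|g\|_{\alpha,q'}=1$, and $ug=\cN(F*\gamma)\nu\kappa$.

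\begin{proposition}\label{prop:exist}
The infimum $\Lambda=\Lambda_\eps$ is attained by a positive $C^1$ function $f$ with $\|f\|=1$ such that:
\begin{itemize}
\item[(i)] $ug=\Lambda\nu\kappa$, $FG=\Lambda P$, $\int I^m=\Lambda^{-a}$ and $P=f^p(\int f^pdh)^{\alpha/p-1}$;
\item[(ii)] $g(\ell,b)$ is even in $b$ and non-decreasing in $|b|$;
\item[(iii)] with constants depending on $\eps$, we have $F+P\le Ce^{-c|x|^2}$, $\jl\kappa\le Ce^{-cy^2}$, $|\nabla\log G|\le C(1+|x|)$ and $\jl|\partial_b\log u|\le C(1+|y|)$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $F^\sharp=(\int I^m)^{-1/a}P/G$. Then $\|F^\sharp e^{-V}\|=1$, and two applications of (\ref{eq:holder}) give
\begin{equation}\label{eq:improve}
\frac{\cN(F*\gamma)}{\|f\|}=\frac{\int FG}{\|f\|}\ge\Big(\int I^m\Big)^{-1/a}=\int F^\sharp G\ge\cN(F^\sharp*\gamma).
\end{equation}

We need uniform bounds on $F^\sharp$. Since $u\le C\jl^{-1}\int F$, we have $Q\ge c\jl^{1-q}(\int F)^q$, and so $\cN(F*\gamma)\ge c\int F$. Normalize $\int F=1$ and suppose that (\ref{eq:ratio}) is at most $\Lambda+1$. Then $\|f\|\ge c$. By (\ref{eq:holder}) with $w=e^{V/2}$, every $\varphi\ge0$ satisfies $\|\varphi e^{-V}\|\le C\int\varphi e^{-V/2}$. It follows that $\cN(F*\gamma)\le C$ and, by subadditivity, that $F$ has mass at least $c$ in a fixed disc. Hence
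\[
c\,e^{-(|y|+C)^2/2\eps}\le\jl u\le C,\qquad\nu\le C\jl^{-m-1}.
\]
The function $w_0=\nu^{1+1/D}\jl^{(m+1)/D}$ is at most $C\nu$, and $\int w_0\ge c$ by H\"older's inequality. By (\ref{eq:g}),
\begin{equation}\label{eq:gbound}
cw_0\le g\le Cw_0\exp\Big(\frac{m+1}D\cdot\frac{(|y|+C)^2}{2\eps}\Big).
\end{equation}
As $m+1<D$, the function $G$ is smooth and $c\le G\le Ce^{C|x|^2}$.

Let $z=y-\theta\cdot x$. For small $c$, the mean of $e^{cz^2}$ under the probability density $g\gamma_\ell/G(x)$ is at most $Ce^{C|x|^2}$. By Jensen's inequality the mean of $|z|$ is at most $C(1+|x|)$, which bounds $|\nabla\log G|$. The same argument with the density $F\gamma_\ell/u$ bounds $\jl|\partial_b\log u|$.

Along a minimizing sequence, the functions $F^\sharp$ are therefore locally equicontinuous and bounded by $Ce^{-c|x|^2}$, and $\int F^\sharp\ge c$. By (\ref{eq:improve}) and dominated convergence, a limit of a subsequence is a minimizer. Any minimizer with $\|f\|=1$ gives equality in (\ref{eq:improve}), so $F=F^\sharp$. This yields (i) and (iii).

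For (ii), let $1/g^*(\ell,\cdot)$ be the symmetric decreasing rearrangement of $1/g(\ell,\cdot)$, and define $G_*,I_*,F_*^\sharp$ from $g^*$. Then $\|g^*\|_{\alpha,q'}=1$ and $g^*$ satisfies (\ref{eq:gbound}). We claim that $\int I_*^m\ge\int I^m$. We have
\[
\int I^m=\Gamma(a/m)^{-m}\int_{\R_+^m}\int_{\R^{1+m}}\prod_{i=1}^ms_i^{\frac am-1}e^{-\frac amV(t,h_i)}e^{-s_iG(t,h_i)}\,dt\,dh\,ds.
\]
For any positive probability density $\varpi$ on $\R$,
\[
e^{-sG(x)}=\lim_{N\to\infty}\Big(\iint\exp\Big(-\frac{s\,g(\ell,\pi_\ell x+z)}{N\varpi(\ell)}\Big)\gamma_\ell(z)\varpi(\ell)\,dz\,d\ell\Big)^N.
\]
Expand the $N$-th powers, fix the variables $s$ and $\ell$, and apply Theorem \ref{thm:BLL} in the variables $t,h,z$. The Gaussian factors are products of symmetric decreasing functions of linear forms, so they are unchanged. They also justify the passage to the limit. This proves the claim; see \cite{CFPP} for a related use of Theorem \ref{thm:BLL}.

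Now $\cN(F_*^\sharp*\gamma)\le(\int I_*^m)^{-1/a}\le\Lambda$, so $F^\sharp_*$ is a minimizer. By the equality case of (\ref{eq:holder}), the function attached to it in (\ref{eq:g}) is $g^*$.
\end{proof}

A change of frame, applied to $f$, $V$ and $\gamma$ and followed by renormalization of $\|f\|$, preserves $\Lambda$ and (i)--(iii). In the rest of this section $f$ is such a minimizer, in any frame. By (i) and (ii), it is even.

\subsection{The second variation}

Let $\E$ denote expectation under the probability density
\[
\Lambda^{-1}F(x)g(\ell,b)\gamma_\ell(b-\pi_\ell x).
\]
Its marginals are $P(x)$ and $\nu(\ell)\kappa(\ell,b)$. For square integrable $\phi(x)$ and $\psi(\ell,b)$, write $\bar\phi=\E[\phi\,|\,t]$, $\bar\psi=\E[\psi\,|\,\ell]$, and
\[
\cH(\phi,\psi)=\Var(\phi+\psi)-p\E(\phi-\bar\phi)^2-\alpha\Var\bar\phi-q'\E(\psi-\bar\psi)^2-\alpha\Var\bar\psi.
\]

\begin{lemma}\label{lem:second}
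We have $\cH\ge0$ and $\E V\le\log(\Lambda/\Lambda_0)$. For $v\in\R^2$,
\begin{equation}\label{eq:transl}
\cH\big(\partial_v\log f,\ (\pi_\ell v)\,\partial_b\log g\big)=\partial_v^2V+\E(\partial_vV)^2.
\end{equation}
\end{lemma}

\begin{proof}
For bounded $\phi,\psi$, the function
\[
\tau\mapsto\log\E e^{\tau(\phi+\psi)}-\log\|fe^{\tau\phi}\|-\log\|ge^{\tau\psi}\|_{\alpha,q'}
\]
is non-negative, by (\ref{eq:holder}) and minimality, and it vanishes at $0$. Its second derivative there is $\cH(\phi,\psi)$. So $\cH\ge0$ by density. Jensen's inequality, applied in $h$ and then in $t$, gives $\|fe^V\|\ge e^{\E V}$. Also $\Lambda_0\|F\|\le\cN(F)\le\Lambda$. This proves the bound on $\E V$.

Let $\phi,\psi$ be the two functions in (\ref{eq:transl}). They are odd, and they are square integrable by (iii). Moreover $\bar\psi=0$, and by (i) and (\ref{eq:g}),
\[
p\phi+(\alpha-p)\bar\phi=\partial_v\log P,\qquad q'\psi=(\pi_\ell v)\partial_b\log\kappa.
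\]
Integration by parts gives
\[
\E[\psi\,|\,x]=\partial_v\log G,\qquad\E[\phi+\partial_vV\,|\,\ell,b]=(\pi_\ell v)\partial_b\log u.
\]
Hence, by (i),
\[
\E[\phi+\psi+\partial_vV\,|\,x]=\partial_v\log P,\qquad\E[\phi+\psi+\partial_vV\,|\,\ell,b]=q'\psi.
\]
Therefore
\begin{align*}
\cH&=\E\phi(\phi+\psi-\partial_v\log P)+\E\psi(\phi+\psi-q'\psi)\\
&=-\E(\phi+\psi)\partial_vV=-\E(\partial_v\log P-\partial_vV)\partial_vV.
\end{align*}
One more integration by parts gives (\ref{eq:transl}).
\end{proof}

Define $\tx=\tx(x)$ in the open unit disc and $\ty=\ty(\ell,b)\in(-1,1)$ by
\begin{equation}\label{eq:tilde}
s:=-\frac{\nabla\log f}A=\frac{\tx}{1-|\tx|^2},\qquad-\frac{\jl\,\partial_b\log u}D=\frac{\ty}{1-\ty^2}.
\end{equation}
For the function in Theorem \ref{thm:plane}, without regularization, one would have $\tx=x$ and $\ty=y$. Consider the vectors in $\R^3$, with coordinates indexed by $1,2,0$,
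\[
\xi=\frac{(\tx,1)}{\sqrt{1-|\tx|^2}},\qquad\eta=\frac{(\theta,\ty)}{\sqrt{1-\ty^2}}.
\]
For the Lorentz form $[\xi,\eta]=\xi_1\eta_1+\xi_2\eta_2-\xi_0\eta_0$ we have $[\xi,\xi]=-1$ and $[\eta,\eta]=1$. Call the frame \emph{balanced} if
\begin{equation}\label{eq:bal}
\E\xi_1^2=\frac{a+1}{aA},\qquad\E\xi_2^2=\frac1a,\qquad\E\xi_1\xi_2=0.
\end{equation}

\begin{proposition}\label{prop:hersch}
A balanced frame exists. In a balanced frame,
\begin{equation}\label{eq:deficit}
A(m+1)\,\E\frac{(\theta\cdot\tx-\ty)^2}{(1-|\tx|^2)(1-\ty^2)}\le\Delta V+\E|\nabla V|^2.
\end{equation}
\end{proposition}

\begin{proof}
A change of frame replaces $s$ by $Ts$, where $T$ is an arbitrary upper triangular matrix with positive diagonal. For $i,j\in\{1,2\}$ we have $\xi_i\xi_j=s_is_j\Upsilon'(|s|^2)$, where
\[
\Upsilon(r)=\int_0^r\Big(\tfrac12+\sqrt{z+\tfrac14}\Big)^{-1}dz.
\]
Since $\E|s\cdot v|>0$ for $v\ne0$, the function
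\[
\E\Upsilon(|Ts|^2)-\frac{2(a+1)}{aA}\log T_{11}-\frac2a\log T_{22}
\]
is coercive. Its stationarity condition at a minimum is (\ref{eq:bal}).

Write $N=a+1$ and $M=m+1$. Expanding the definition of $\cH$,
\begin{align*}
\cH(-A\phi,M\psi)={}&mA\,\E\phi^2-k_1\E\bar\phi^2-\tfrac{A^2}N(\E\phi)^2\\
&+DM\,\E\psi^2-k_2\E\bar\psi^2-\tfrac{M^2}N(\E\psi)^2-2AM(\E\phi\psi-\E\phi\,\E\psi),
\end{align*}
where
\[
k_1=mA-\frac{A^2}N=\frac{aA(m-1)}N\ge0,\qquad k_2=DM-\frac{M^2}N=\frac{aM(D+1)}N>0.
\]
Let $\Phi=\xi\otimes\xi$ and $\Psi=\eta\otimes\eta$. Their entries are square integrable by (iii). With $\epsilon_1=\epsilon_2=1$ and $\epsilon_0=-1$, put
\[
\Sigma=\sum_{i,j}\epsilon_i\epsilon_j\,\cH(-A\Phi_{ij},M\Psi_{ij}).
\]
The terms with a negative sign are those with exactly one index equal to $0$. For these, $-A\Phi_{i0}=\partial_i\log f$ and $M\Psi_{i0}=(\pi_\ell e_i)\partial_b\log g$. Lemma \ref{lem:second} therefore gives
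\begin{equation}\label{eq:lower}
\Sigma\ge-2(\Delta V+\E|\nabla V|^2).
\end{equation}

For the upper bound, write $\{X,Y\}=\sum\epsilon_i\epsilon_jX_{ij}Y_{ij}$ and $\{X\}=\{X,X\}$. Then $\{\Phi\}=\{\Psi\}=1$ and $\{\Phi,\Psi\}=[\xi,\eta]^2$. With $U=\E\Phi$ and $W=\E\Psi$,
\begin{align*}
\Sigma+2AM\,\E[\xi,\eta]^2={}&mA+DM-k_1\E\{\bar\Phi\}-k_2\E\{\bar\Psi\}\\
&-\tfrac{A^2}N\{U\}-\tfrac{M^2}N\{W\}+2AM\{U,W\}.
\end{align*}
We show that the right-hand side is at most $0$. Together with (\ref{eq:lower}), this is (\ref{eq:deficit}).

By (\ref{eq:bal}) and evenness, $AU=a^{-1}\operatorname{diag}(N,A,ND)$. The matrix $\bar\Phi$ is positive semidefinite, so $\bar\Phi_{10}^2\le\bar\Phi_{11}\bar\Phi_{00}$. Also $\bar\Phi_{20}=\E[s_2\,|\,t]=0$, because the conditional density of $h$ is proportional to $f^p$. Hence
\[
\{\bar\Phi\}\ge\bar\Phi_{22}^2+(\bar\Phi_{00}-\bar\Phi_{11})^2=\bar\Phi_{22}^2+(1+\bar\Phi_{22})^2,
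\]
and Jensen's inequality gives $\E\{\bar\Phi\}\ge(1+N^2)/a^2$.

Let $w_i=W_{ii}$ for $i=1,2$, and $\beta=W_{00}=w_1+w_2-1$. By evenness $\bar\Psi_{10}=\bar\Psi_{20}=0$. The upper $2\times2$ block of $\bar\Psi$ is $(1+\bar\Psi_{00})\,\theta\otimes\theta$. Thus
\[
\E\{\bar\Psi\}\ge\beta^2+(1+\beta)^2,\qquad\{W\}\ge w_1^2+w_2^2+\beta^2.
\]
Inserting these bounds, we obtain the concave quadratic function
\begin{align*}
H(w_1,w_2)={}&mA+DM-k_1\frac{1+N^2}{a^2}-k_2(\beta^2+(1+\beta)^2)-\frac{N^2+A^2+N^2D^2}{a^2N}\\
&-\frac{M^2}N(w_1^2+w_2^2+\beta^2)+\frac{2M}a(Nw_1+Aw_2+ND\beta).
\end{align*}
At the point $(w_1,w_2)=\frac N{aM}(1,m)$, where $\beta=1/a$, we compute
\begin{align*}
\tfrac{aN}{2M}\,\partial_1H&=(D+1)(N^2-a(a+2))-N-M=0,\\
\tfrac a{2M}(\partial_2-\partial_1)H&=A-N-(m-1)=0,\\
a^2H&=N(A^2+M^2-D^2-m^2+2N-2)=0.
\end{align*}
So $H\le0$ everywhere.
\end{proof}

\section{A functional isoperimetric inequality in the plane}\label{sec:plane}

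We now prove Theorem \ref{thm:plane}. Take $\eps_j\to0$ and minimizers as in Proposition \ref{prop:exist}. From here on constants do not depend on $j$, and we often drop this index.

\begin{lemma}\label{lem:compact}
In suitable balanced frames, and along a subsequence, the following hold.
\begin{itemize}
\item[(a)] $V_j\to0$, $\E|\nabla V_j|^2\to0$, and $\gamma$ tends to the point mass at $0$.
\item[(b)] $F_j\to F_\infty$ in $L^1$, where $F_\infty\neq0$ is bounded and attains $\Lambda_0$.
\item[(c)] There is a symmetric open convex set $\Omega$ such that $F_\infty=0$ a.e.\ off $\Omega$, and the $F_j$ are eventually bounded below by a positive constant on each compact subset of $\Omega$.
\item[(d)] $F_j\le CP_j$, and $g_j\ge c$ on $J_j\times\R$, for sets $J_j\subset[-C,C]$ with $|J_j|\ge c$.
\end{itemize}
\end{lemma}

\begin{proof}
We first work in an auxiliary frame.

\emph{Step 1: pointwise bounds.} Since $\nu=\Lambda^aQ^{-D}$ and $\|F\|\ge1$, Lemma \ref{lem:two} and (\ref{eq:jensen}) give $\nu(\ell)\nu(\ell')|\ell-\ell'|^2\le C$. Choose the frame so that $\sup\nu=1$ and $\nu(0)\ge1/2$. Then $\nu\le\min(1,C\ell^{-2})$. So $\nu\ge c$ on a set $J\subset[-C,C]$ with $|J|\ge1/2$. A dilation leaves $\nu$ unchanged and multiplies $\int F$ by a non-zero power of the scale. We use it to arrange $\int F=1$.

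The density $\kappa(\ell,\cdot)$ is even and unimodal, so $\kappa\le1/(2|b|)$. Hence $g\ge c|b|^{(m+1)/a}$ for $\ell\in J$. The function $g(\ell,\cdot)*\gamma_\ell$ is even, non-decreasing in $|b|$, and at least $g(\ell,\cdot)/2$. Thus, with $\lambda=G(0)$,
\[
G(x)\ge\max(\lambda,\,c|x|^{(m+1)/a}).
\]
It follows that $I\le C\lambda^{-a/(m(m+1))}$. By Proposition \ref{prop:exist}(i),
\begin{equation}\label{eq:F}
F=\Lambda^{1+a}e^{-aV/m}G^{-A/m}I^{m-1},
\end{equation}
so $\sup F\le C\lambda^{-1-2a/(m+1)}$. On the other hand,
\[
\int_Ju(\ell,0)\,d\ell\le C\int\frac{(F*\gamma)(x)}{|x|}\,dx\le C(\sup F)^{1/2}.
\]
Applying (\ref{eq:g}) on the half of $J$ where $u(\ell,0)$ is smallest, we get
\[
\lambda\ge\int g(\ell,0)\,d\ell\ge c(\sup F)^{-\frac{m+1}{2D}}\ge c\lambda^{\frac{D+a}{2D}}.
\]
Since $a<D$, this forces $\lambda\ge c$. Consequently $F\le CP$, $I\le C(1+|t|)^{-1/m}$, and
\begin{equation}\label{eq:dom}
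F(x)\le C(1+|x|)^{-\frac{m+1}a-\frac{m+1}m}(1+|t|)^{-\frac{m-1}m}.
\end{equation}
The right-hand side is integrable on $\R^2$, and its integrals along lines are bounded. Hence
\begin{equation}\label{eq:uQ}
u\le C/\jl,\qquad Q\ge c\jl^{1-q},\qquad\kappa\le C/\jl.
\end{equation}
This proves (d).

\emph{Step 2: convergence.} By (\ref{eq:dom}) and $\int F=1$, the norm of the form $V$ is at most $C\int VF\le C\,\E V$. This tends to $0$ by Lemma \ref{lem:second}. So $V\to0$ and $\E|\nabla V|^2\le C\|V\|\,\E V\to0$.

Since $\kappa$ is unimodal and $\partial_b\log g$ is a constant multiple of $\partial_b\log\kappa$,
\[
\E|\nabla\log G|\le\E\jl|\partial_b\log g|=C\int\nu(\ell)\jl\kappa(\ell,0)\,d\ell\le C.
\]
Also $(\log I)'=-\frac am\E[\partial_t\log(e^VG)\,|\,t]$. By (\ref{eq:F}) we obtain $\E|s|\le C$, and hence $\int|\nabla F|\le C$. Along a subsequence, $F_j\to F_\infty$ in $L^1$ and almost everywhere, with $\int F_\infty=1$.

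For $\ell\in J$ we have $(\sup_bu)^{q-1}\le Q\le C$, so $\gamma_\ell$ has bounded variance. Thus the covariance of $\gamma$ is bounded, and we may assume $\gamma\to\gamma_\infty$.

\emph{Step 3: the limit is a minimizer.} This is a subadditivity argument as in \cite{Lio}. Fix large $S$ and $r$. Let $F^{\rm out}=F1_{\{|x|>r\}}$ and $Q^S(\ell)=\int_{|y|\le S}u^q\,db$. By (\ref{eq:dom}), $R(F^{\rm out}*\gamma)\le Cr^{-1/m}/\jl$. Together with (\ref{eq:uQ}), this gives
\[
(1+CSr^{-q/m})\,Q\ge Q^S+Q_{F^{\rm out}*\gamma}.
\]
Take $L^{-D}$ norms and use (\ref{eq:mink}):
\[
(1+CSr^{-q/m})\Lambda^q\ge\|Q^S\|_{-D}+\Lambda_0^q\|F^{\rm out}\|^q.
\]
Let $\delta=\|F_\infty\|^p$, which is at most $1$ by Fatou's lemma. Subadditivity gives $\liminf_j\|F^{\rm out}\|^p\ge1-\delta$. Since $Q^S\ge c\jl^{1-q}$, dominated convergence applies to $\|Q^S\|_{-D}$. Letting $j$, then $r$, then $S$ tend to infinity, we find
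\[
\cN(F_\infty*\gamma_\infty)^q\le\Lambda_0^q\big(1-(1-\delta)^{q/p}\big)\le\Lambda_0^q\,\delta^{q/p}=\Lambda_0^q\|F_\infty\|^q,
\]
because $q<p$. But $\cN(F_\infty*\gamma_\infty)\ge\cN(F_\infty)\ge\Lambda_0\|F_\infty\|$. So $F_\infty$ is a minimizer, and strictness in (\ref{eq:jensen}) shows that $\gamma_\infty$ is a point mass. This proves (a) and (b).

\emph{Step 4: the support.} Let $\Omega$ be the interior of the convex hull of the points where $F_j\to F_\infty>0$. At such points $G_j$ is bounded, by (\ref{eq:F}). Property (ii) gives $G(x)\le\sum_iG(x_i)$ whenever $x$ is a convex combination of the $x_i$. So $G_j$ is bounded on compact subsets of $\Omega$. Then $I_j$ is bounded below there, and so is $F_j$. This proves (c).

\emph{Step 5: balancing.} Let $T_j$ be the matrix in the proof of Proposition \ref{prop:hersch}, and let $\xi$ refer to the balanced frame. It suffices to show that $T_j$ and $T_j^{-1}$ are bounded, since (a)--(d) survive a convergent sequence of changes of frame.

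A fixed disc carries half the mass of $F$, so $\int|\partial_vF|\ge c|v|$. Hence $\E|s\cdot v|\ge c|v|$ for large $j$. As $\E|T_js|\le\E\xi_0^2\le C$, the matrices $T_j$ are bounded. Conversely, for unit $v$, (\ref{eq:bal}) gives
\[
c\le\E(v_1\xi_1+v_2\xi_2)^2\le\E|v\cdot T_js|\le C|T_j^{\top}v|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We identify $F_\infty$. For fixed $\ell$ define measures in the variables $(x,b)$ by
\[
d\varrho_j=F_j(x)\gamma_\ell(b-\pi_\ell x)\,dx\,db,\qquad d\sigma_j=(1-|\tx|^2)^{-1}d\varrho_j.
\]
Their $x$-marginals do not depend on $\ell$. Their masses are bounded, by (d) and (\ref{eq:bal}). By (a), $y-\theta\cdot x\to0$ in measure with respect to both.

By (\ref{eq:deficit}), (a) and (d), we can choose four uniformly separated values $\ell=\ell_j^1,\dots,\ell_j^4$ in $J_j$ for which
\begin{equation}\label{eq:four}
\int(\theta\cdot\tx-\ty)^2\,d\sigma_j\to0.
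\end{equation}
We may assume that these values converge. By (\ref{eq:tilde}),
\begin{equation}\label{eq:grad}
\nabla F_j=-A\,\tx\,(1-|\tx|^2)^{-1}F_j+F_j\nabla V_j,
\end{equation}
and the last term tends to $0$ in $L^1$.

\emph{Step 1: $\tx$ converges to a homothety on $\Omega$.} By (\ref{eq:four}) and (c), $\theta\cdot\tx$ differs from a function of $\theta\cdot x$ by $o(1)$ in $L^2_{\rm loc}(\Omega)$. So $\partial_{\theta^\perp}(\theta\cdot\tx)\to0$ in $H^{-1}_{\rm loc}(\Omega)$. For three distinct directions, the matrices $\theta\otimes\theta^\perp$ span the traceless matrices. Hence the traceless part of the derivative of $\tx$ tends to $0$ in $H^{-1}_{\rm loc}(\Omega)$.

In particular $\bar\partial(\tx_1+i\tx_2)\to0$ in that space. Since $\tx$ is bounded and $\bar\partial$ is elliptic, a subsequence converges in $L^2_{\rm loc}(\Omega)$. The limit is odd, and its derivative is a multiple of the identity. As $\Omega$ is connected, the limit is $\tau x$ for a constant $\tau$. By (b) and (c), $\tx-\tau x\to0$ in $\varrho_j$-measure.

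\emph{Step 2: the convergence also holds in $\sigma_j$-measure.} We have
\[
\int\theta\cdot\nabla F_j(x)\,\gamma_\ell(b-\pi_\ell x)\,dx=\jl\,\partial_bu=-\frac{D\ty}{1-\ty^2}\,u.
\]
Multiply by $(1-\ty^2)\chi(b)$, where $|\chi|\le1$, and integrate in $b$. By (\ref{eq:grad}),
\begin{equation}\label{eq:test}
A\int(\theta\cdot\tx)(1-\ty^2)\chi\,d\sigma_j=D\int\ty\chi\,d\varrho_j+o(1),
\end{equation}
uniformly in $\chi$. Take $\chi=\ty\min(1,(\ty-\tau y)^2)$. The right-hand side tends to $0$, by (\ref{eq:four}) and Step 1. On the left we may replace $\ty$ by $\theta\cdot\tx$ and $y$ by $\theta\cdot x$. Thus, for each of the four directions,
\[
\int(\theta\cdot\tx)^2\big(1-(\theta\cdot\tx)^2\big)\min\big(1,(\theta\cdot(\tx-\tau x))^2\big)\,d\sigma_j\to0.
\]
Where $|\tx|\ge1/2$, at most one of the directions is nearly orthogonal to $\tx$ and at most one is nearly parallel to it. For the other two, $(\theta\cdot\tx)^2(1-(\theta\cdot\tx)^2)\ge c$. So $\tx-\tau x\to0$ in $\sigma_j$-measure on this set. Where $|\tx|<1/2$ we have $\sigma_j\le\frac43\varrho_j$, and Step 1 applies.

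\emph{Step 3: conclusion.} If $\tau=0$, then (\ref{eq:grad}) gives $\nabla F_\infty=0$, which is impossible. So $\tau\ne0$. The $x$-marginals of $\sigma_j$ are then tight, and a subsequence converges to a measure $\sigma$ on $\{|\tau x|\le1\}$. In the limit,
\[
\nabla F_\infty=-A\tau x\,\sigma,\qquad F_\infty\,dx=(1-\tau^2|x|^2)\,\sigma.
\]
Hence $F_\infty$ is a multiple of $(1-\tau^2|x|^2)_+^{A/(2\tau)}$. Since it is bounded, $\tau>0$.

Finally take $\chi=\ty$ in (\ref{eq:test}), and write $Y=\tau\,\theta\cdot x$ for the limiting direction $\theta$. Then
\[
D\int Y^2F_\infty=A\int Y^2(1-Y^2)\,d\sigma=\tau\int(1-3Y^2)F_\infty,
\]
where the second equality uses $AY\sigma=-\partial_\theta F_\infty$. For this profile, $\int Y^2F_\infty=(A/\tau+4)^{-1}\int F_\infty$. So $D=A+\tau$, that is, $\tau=1$. By (b), $(1-|x|^2)_+^{A/2}$ attains $\Lambda_0$.
\end{proof}

\section{Integral inequalities on $G_{n,k}$}\label{sec:grass}

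Call $\rho$ \emph{ellipsoidal} if $\rho=\varphi_+^{1/2}$, where $\varphi$ is a quadratic polynomial with negative definite quadratic part. This class is closed under restriction to flats. It is also closed under $\rho\mapsto(\int_{\R^d}\rho^s)^{1/(s+d)}$, where we integrate out $d$ of the variables. Parallel non-zero restrictions of an ellipsoidal function differ only by translation and by a scaling $\rho\mapsto\lambda\rho(\cdot/\lambda)$. This gives equality in each use of (\ref{eq:mink}) below.

Given $a>0$, write $\bar\rho=(\int\rho^a\,dh)^{1/(a+1)}$, where $h$ is the last variable. The constants $C$ in the next two statements depend only on the exponents and dimensions.

\begin{lemma}\label{lem:row}
Let $r$ and $A-a$ be positive integers, and let $D=A+r$. For $\rho\ge0$ on $\R^r\times\R$ put
\[
q_\rho(\ell)=\int_\R\Big(\int_{\R^r}\rho(y,b+\ell\cdot y)^A\,dy\Big)^{a/D}db.
\]
There is a constant $C$ such that
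\[
\int_{\R^r}q_\rho^{-D}\,d\ell\le C\Big(\int_{\R^r}\bar\rho^A\Big)^{-(a+1)},
\]
with equality for ellipsoidal $\rho$.
\end{lemma}

\begin{proof}
For $r=1$ this is Theorem \ref{thm:plane} with $f=\rho^A$. For $r>1$ write $y=(t,y')$ and $\ell=(\ell_1,\ell')$, and let $\rho_t=\rho(t,\cdot)$. Apply the case $r=1$, with $D-1$ in place of $A$, to
\[
\rho^{\ell'}(t,b)=\Big(\int\rho(t,y',b+\ell'\cdot y')^A\,dy'\Big)^{1/(D-1)}.
\]
Since $\int(\rho^{\ell'})^a\,db=q_{\rho_t}(\ell')$, this and (\ref{eq:mink}) give
\begin{align*}
\int q_\rho^{-D}d\ell&\le C\int\Big(\int q_{\rho_t}(\ell')^{\frac{D-1}{a+1}}dt\Big)^{-(a+1)}d\ell'\\
&\le C\Big(\int\Big(\int q_{\rho_t}^{-(D-1)}d\ell'\Big)^{-\frac1{a+1}}dt\Big)^{-(a+1)}.
\end{align*}
Now apply the induction hypothesis to each $\rho_t$. All steps are equalities for ellipsoidal $\rho$.
\end{proof}

\begin{proposition}\label{prop:matrix}
Let $k,r\ge1$, $A=a+k$ and $D=A+r$. There is a constant $C$ such that, for $\rho\ge0$ on $\R^r\times\R^k$,
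\[
\int_{\R^{k\times r}}\Big[\int_{\R^k}\Big(\int_{\R^r}\rho(y,b+Ly)^A\,dy\Big)^{a/D}db\Big]^{-D}dL\le C\Big(\int\rho^a\Big)^{-A},
\]
with equality for ellipsoidal $\rho$.
\end{proposition}

\begin{proof}
For $k=1$ this is Lemma \ref{lem:row}. For $k>1$ let $\ell$ be the last row of $L$ and $L'$ the remaining rows. For $b'\in\R^{k-1}$ put $\rho_{L',b'}(y,h)=\rho(y,b'+L'y,h)$. The expression in square brackets equals $\int q_{\rho_{L',b'}}(\ell)\,db'$. By (\ref{eq:mink}) and Lemma \ref{lem:row}, the left-hand side is at most
\[
\int\Big[\int\Big(\int q_{\rho_{L',b'}}^{-D}d\ell\Big)^{-\frac1D}db'\Big]^{-D}dL'
\le C\int\Big[\int\Big(\int\bar\rho(y,b'+L'y)^A\,dy\Big)^{\frac{a+1}D}db'\Big]^{-D}dL'.
\]
The last integral is the left-hand side of the proposition for $\bar\rho$, with $(a+1,k-1)$ in place of $(a,k)$. The exponents $A$ and $D$ are unchanged, and $\int\bar\rho^{a+1}=\int\rho^a$. Induction on $k$ completes the proof, including the equality statement.
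\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $r=n-k$. Almost every $E$ satisfies $E^\perp=\{(y,Ly):y\in\R^r\}$ for a unique $L$. In this chart $dE=c_{n,k}J^{-n}dL$, where $J=\det(\mathrm{Id}+L^\top L)^{1/2}$. For $z=P_E(0,b)$ we have
\[
dz=J^{-1}db,\qquad f_E(z)=J\int f(y,b+Ly)\,dy.
\]
The powers of $J$ cancel. So the left-hand side of (\ref{eq:main}) is $c_{n,k}$ times that of Proposition \ref{prop:matrix}, with $\rho=f^{1/(a+k)}$. The constant is found by taking $\rho=(1-|x|^2)_+^{1/2}$ and using $\int_{\R^d}(1-|x|^2)_+^{s/2}dx=\omega_{d+s}/\omega_s$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{thm:sets}]
For $f=1_K$, H\"older's inequality gives
\[
\Big(\int_Ef_E^{a/(a+n)}\Big)^{a+n}\le|P_EK|^n|K|^a.
\]
Insert this in (\ref{eq:main}) and let $a\to0$. Balls give equality, and by affine invariance so do ellipsoids.
\end{proof}

\subsection{The equality case}

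For compact $K\subset\R^2$ let $S(\ell)=|\pi_\ell K|$, and let $\lambda(t)$ be the length of the vertical section at $t$. Let $k\ge1$ be an integer. Apply Lemma \ref{lem:row} with $r=1$, $\rho=1_K$ and $A=a+k$, and let $a\to0$ as above. This gives
\begin{equation}\label{eq:zero}
\int S^{-k-1}d\ell\cdot\int\lambda^k\,dt\le C_k,
\end{equation}
with equality for ellipses.

\begin{lemma}\label{lem:gap}
Suppose $|K|>0$ and equality holds in (\ref{eq:zero}). Then no vertical line disjoint from $K$ has parts of $K$ of positive area on both sides.
\end{lemma}

\begin{proof}
Let $K_0=\{x:|\pi_\ell x|\le S(\ell)/2\text{ for all }\ell\}$, with corresponding functions $S_0\le S$ and $\lambda_0$. For integers $i\ge1$,
\[
\int\lambda^i\,dt\le\int\prod_{\ell}\prod_{j=1}^i1_{\pi_\ell K}(h_j-\ell t)\,dt\,dh,
\]
where $\ell$ runs over any finite set. Theorem \ref{thm:BLL} and a passage to the limit give $\int\lambda^i\le\int\lambda_0^i$. Hence $K_0$ also gives equality in (\ref{eq:zero}), $S_0=S$ a.e., and $\int\lambda_0^k=\int\lambda^k$.

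The inequality $\int\lambda^i\le\int\lambda_0^i$ holds for $i=0$ as well, if $\lambda^0$ means $1_{\{\lambda>0\}}$. Indeed, the marginals of $1_K$ depend continuously in $L^1$ on the direction, so
\[
|\{\lambda>0\}|\le\lim_{\ell\to\infty}S_0(\ell)/\jl=|\{\lambda_0>0\}|.
\]
Apply (\ref{eq:zero}) to $K_0+[0,\delta e_2]$ and differentiate at $\delta=0$. We obtain
\begin{equation}\label{eq:first}
\frac{k\int\lambda^{k-1}}{\int\lambda^k}\le\frac{k\int\lambda_0^{k-1}}{\int\lambda_0^k}\le\frac{(k+1)\int S^{-k-2}}{\int S^{-k-1}}.
\end{equation}

We now use a truncation of the kind employed in \cite{Bur}. Let
\[
K^\delta=\{x\in K:|\{s>0:x+se_2\in K\}|\ge\delta\}.
\]
This set is compact, and its vertical sections have length $(\lambda-\delta)_+$. Above each point of $\pi_\ell K^\delta$ lies a subset of $\pi_\ell K$ of measure at least $\delta$. So $|\pi_\ell K^\delta|\le S(\ell)-\delta$ for small $\delta$.

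Suppose a vertical line splits $K$ as in the statement. For $|\ell|\ge\ell_0$ the two parts have disjoint images under $\pi_\ell$. Treating them separately gives $|\pi_\ell K^\delta|\le S(\ell)-2\delta$ for these $\ell$. Applying (\ref{eq:zero}) to $K^\delta$ and letting $\delta\to0$, we get
\[
\frac{(k+1)\big(\int S^{-k-2}+\int_{|\ell|\ge\ell_0}S^{-k-2}\big)}{\int S^{-k-1}}\le\frac{k\int\lambda^{k-1}}{\int\lambda^k}.
\]
This contradicts (\ref{eq:first}).
\end{proof}

\begin{proof}[Proof of the equality case in Theorem \ref{thm:sets}]
For compact sets, the two inductions above can be started at $a=0$, from (\ref{eq:zero}). In Lemma \ref{lem:row}, read $q_\rho(\ell)$ as $|\{h-\ell\cdot y:(y,h)\in K\}|$ and $\bar\rho$ as the length of the section in the direction $h$. Read $\rho^{\ell'}$ as the planar set $\{(t,h-\ell'\cdot y'):(t,y',h)\in K\}$. The proofs are unchanged, and the inductive step of Proposition \ref{prop:matrix} leads to the case $a=1$. Balls give equality at each step, so this is a second derivation of (\ref{eq:sets}) with the same constant.

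Let a compact set $K$ give equality. Then almost every section $K_{L',b'}$ of positive volume gives equality in Lemma \ref{lem:row}, with $a=0$ and $A=k$. Following the induction on $r$, almost all of its planar slices of positive area give equality in (\ref{eq:zero}). The same holds for every rotation of $K$. By Fubini's theorem, for almost every $2$-flat $\Pi$ with $|K\cap\Pi|>0$, the set $K\cap\Pi$ gives equality in (\ref{eq:zero}) for almost every choice of the vertical direction in $\Pi$.

Let $K_\Pi$ be the support of area measure restricted to $K\cap\Pi$. It gives equality as well. A line that misses $K_\Pi$ and separates it has positive area on both sides, and it keeps these properties under small rotations. By Lemma \ref{lem:gap} there is no such line. So $K_\Pi$ has the same projections as its convex hull. By (\ref{eq:zero}), the two sets differ by a null set. Since $K_\Pi$ is closed, it is convex.

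It follows that $[x,x']\subset K$ for almost every $(x,x')\in K\times K$. As $K$ is closed, this holds for all $x,x'$ in the support $K_1$ of $1_K\,dx$. Every point of such a segment again lies in $K_1$, as one sees by varying an endpoint. Thus $K_1\subset K$ is a convex body of the same volume, and it gives equality in (\ref{eq:sets}). By \cite{MY} it is an ellipsoid.
\end{proof}

\section{Bounds for marginals}\label{sec:marg}

For a probability density $f$ and $0<q<1$, let $V_q(f)=(\int f^q)^{1/(1-q)}$ be the exponential of its R\'enyi entropy. Then $V_q(f)\ge\|f\|_\infty^{-1}$.

\begin{corollary}
Let $1\le k\le n-1$, $a>0$ and $s>1$. Let $f$ be a probability density on $\R^n$, and let $K$ be a Borel set of finite positive volume. Each of the inequalities
\[
V_{\frac a{a+n}}(f_E)^{1/k}\ge\frac1s\Big(\frac{\omega_{a+k}^n}{\omega_a^{n-k}\omega_{a+n}^k}\Big)^{\frac1{kn}}V_{\frac a{a+k}}(f)^{1/n},
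\qquad
\Big(\frac{|P_EK|}{\omega_k}\Big)^{1/k}\ge\frac1s\Big(\frac{|K|}{\omega_n}\Big)^{1/n}
\]
holds for all $E$ outside a set of Haar measure at most $s^{-kn}$.
\end{corollary}

\begin{proof}
The left-hand side of (\ref{eq:main}) is $\int V_{a/(a+n)}(f_E)^{-n}dE$. Its right-hand side is the constant times $V_{a/(a+k)}(f)^{-k}$. Apply Markov's inequality to (\ref{eq:main}) and to (\ref{eq:sets}).
\end{proof}

\subsection{Concluding remarks}

By Jensen's inequality, (\ref{eq:sets}) shows that among Borel sets of a given volume, balls minimize every power mean of $|P_EK|$ of order at least $-n$. Order $0$ is the sharp averaged Loomis--Whitney inequality, obtained for convex bodies in \cite{MY}.

The proof of (\ref{eq:sets}) uses neither Steiner symmetrization of $K$ nor any earlier affine isoperimetric inequality. It therefore gives a new proof of the inequality of Milman and Yehudayoff, including Petty's projection inequality and the Blaschke--Santal\'o inequality for symmetric bodies.

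We have not classified the extremizers of (\ref{eq:main}), nor the non-compact sets giving equality in (\ref{eq:sets}). The argument of Section \ref{sec:plane} identifies only those minimizers that are limits of the regularized problem.

\end{document}
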